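\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\ls}{\lesssim}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Vanishing viscosity limit past an airfoil]
{Vanishing viscosity limit of the steady Navier--Stokes equations past an
airfoil and the Kutta condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 2D steady Navier--Stokes equations outside an airfoil with a sharp
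trailing edge, under the Navier slip condition. The Euler equations leave the
circulation around the airfoil, and hence the lift, undetermined. We prove that
for every small viscosity there is a solution with the prescribed velocity at
infinity which is uniformly close to the potential flow satisfying the Kutta
condition. The force on the airfoil converges to the Kutta--Joukowski lift.
Thickness, camber and angle of attack need not be small, and the slip length may
vanish like a power of the viscosity. As in the Prandtl--Batchelor theory, the
proof rests on a solvability condition along a closed contour. Here this
condition fixes the strength of a vorticity singularity at the trailing edge.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cB\subset\mathbb R^2=\mathbb C$ be an \emph{airfoil}. By this we mean a
closed Jordan domain bounded by a regular arc which is $C^\infty$ up to its two
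ends. The ends meet at a point $z_T$, the trailing edge, with interior angle
\[
\sigma\pi,\qquad 0\le\sigma<\tfrac12 .
\]
The value $\sigma=0$ is a cusp. In $\Omega=\mathbb C\setminus\cB$ we consider
\begin{equation}\label{ns}
\left\{
\begin{aligned}
&u\cdot\na u+\na p-\nu\Delta u=0,\qquad \operatorname{div}u=0
 &&\text{in }\Omega,\\
&u\cdot n=0,\qquad 2(Du\,n)\cdot\tau=\ell^{-1}u\cdot\tau
 &&\text{on }\p\Omega\setminus\{z_T\},\\
&u\to e_1=(1,0)&&\text{as }|z|\to\infty .
\end{aligned}
\right.
\end{equation}
Here $\nu>0$ is the viscosity, $Du$ is the symmetric gradient, $n$ is the unit
normal pointing into the fluid, $\tau$ is the unit tangent, and
$\ell\in(0,\infty]$ is the slip length. The wall is stress-free when
$\ell=\infty$, and $\ell=0$ would be the no-slip condition. The force on the
airfoil is
\begin{equation}\label{force}
\mathbf F=\oint_{\mathcal C}\big(2\nu Du\,n-pn-(u\cdot n)u\big)\,dl ,
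\end{equation}
where $\mathcal C$ is any smooth Jordan curve around $\cB$, with outer normal $n$.

Setting $\nu=0$ gives the steady Euler equations with $u\cdot n=0$. They have a
one-parameter family of irrotational solutions. Let $Z$ map
$D=\{|\zeta|>1\}$ conformally onto $\Omega$, and choose the unit of length so
that $Z(\zeta)=\zeta+O(1)$ at infinity. For each $\Gamma\in\mathbb R$, the
velocity $u_\Gamma$ with complex conjugate
\[
\overline{u_\Gamma}(Z(\zeta))
=\frac1{Z'(\zeta)}\Big(1-\frac1{\zeta^2}+\frac{i\Gamma}{2\pi\zeta}\Big)
\]
is an Euler flow tending to $e_1$. By the Kutta--Joukowski theorem its force
\eqref{force} is $(0,\Gamma)$.

Write $\zeta_T=Z^{-1}(z_T)=e^{-i\alpha}$. The number $\alpha$ is the angle of
attack, measured from the direction of zero lift, and we assume
$|\alpha|<\pi/2$. The \emph{Kutta condition} is the postulate that the relevant
flow is the only $u_\Gamma$ which is bounded at $z_T$, namely
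\begin{equation}\label{kutta}
u_*:=u_{\Gamma_*},\qquad \Gamma_*=4\pi\sin\alpha .
\end{equation}
Our main result obtains this flow from \eqref{ns}.

\begin{theorem}\label{main}
There are constants $\delta_0,C>0$, depending only on $\cB$, with the following
property. Let $0<\nu\le\frac12$ and $0<\ell\le\infty$ satisfy
\begin{equation}\label{delta}
\delta:=\nu^{\frac12-\sigma}\,(1+\ell^{-1})\,\log^2\frac1\nu\ \le\ \delta_0 .
\end{equation}
Then \eqref{ns} has a solution $(u,p)$ which is smooth in
$\overline\Omega\setminus\{z_T\}$, has $\na u\in L^2(\Omega)$ and
$p\in L^2_{\rm loc}(\overline\Omega)$, and satisfies
\[
\|u-u_*\|_{L^\infty(\Omega)}+\big|\mathbf F-(0,4\pi\sin\alpha)\big|\le C\delta .
\]
\end{theorem}

\begin{remark}
We point out three features of the theorem.
\begin{itemize}
\item \textbf{Lift and drag.} The lift converges to the Kutta--Joukowski value
and the drag converges to zero. The convergence of the velocity is uniform up to
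the trailing edge.
\item \textbf{Vanishing slip length.} Condition \eqref{delta} holds for small
$\nu$ when $\ell$ is fixed. It also holds when $\ell=\nu^\theta$ with
$\theta<\frac12-\sigma$. For a cusp this is the whole range of powers for which
the slip length exceeds the Prandtl thickness $\sqrt\nu$.
\item \textbf{The whole plane at large Reynolds number.} There is no symmetry
assumption, body force or artificial outer boundary. The velocity $e_1$ is
attained uniformly at infinity.
\end{itemize}
\end{remark}

\begin{remark}
The theorem does not cover the no-slip condition, for which the boundary layer
may separate and the airfoil may stall. It does not assert uniqueness or
stability of the solution. The curvature is bounded up to the trailing edge, so
the exact Joukowski profiles, whose curvature blows up there, are not included.
\end{remark}

The condition \eqref{kutta} goes back to Kutta \cite{Kutta} and Joukowski
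\cite{Jouk}, and it is usually attributed to viscosity. Howarth \cite{Howarth}
and Sears \cite{Sears} determined the circulation formally from the requirement
that no net vorticity is shed into the wake. Brown and Stewartson \cite{BS}
analysed the trailing edge by matched asymptotics; see also the survey
\cite{Crighton}. The role of viscosity is still debated, and Gonzalez and Taha
\cite{GT22} have proposed an inviscid variational criterion. We know of no
earlier theorem that produces $u_*$ as a limit of solutions of the steady
Navier--Stokes equations, with either a slip or a no-slip wall.

Rigorous selection results are available for flows with closed streamlines.
Prandtl \cite{Prandtl} and Batchelor \cite{Batchelor} showed that the vorticity
of such a limit must be constant, and Batchelor and Wood \cite{Wood} found the
constant from a solvability condition for the boundary layer. This was justified
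in a disk by Fei, Gao, Lin and Tao \cite{FGLT}, and in a periodic strip with one
wall at rest by Fei, Pan and Zhao \cite{FPZ}. Drivas, Iyer and Nguyen \cite{DIN}
constructed the boundary layer in non-circular domains. Recent work treats an
expanding annulus \cite{PZZ}, counter-moving walls \cite{JT}, a periodic channel
with Navier friction \cite{CWW}, and the inviscid limit as a selection principle
\cite{GXX}. Steady Prandtl expansions along a flat wall are justified in
\cite{GN,GVM,GI}. None of these works concerns the flow past a body with a
corner. For the unsteady inviscid limit with slip in smooth domains see
\cite{CMR,IS}. There the circulation is inherited from the initial data.

A separate difficulty is the condition at infinity. Leray \cite{Leray}
constructed plane exterior flows for all $\nu$, but could not show that they
attain the prescribed limit. Their behaviour at infinity was studied by Gilbarg
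and Weinberger \cite{GW} and Amick \cite{Amick}. For a no-slip wall the limit is
known to be attained at small Reynolds number \cite{FS,KR}.

Our selection mechanism is analogous to the one used in \cite{FPZ}. There a free constant of
the Euler flow is fixed by integrating the viscous equation around closed
streamlines, and the error is estimated with the degenerate Euler speed as a
weight. Both features have counterparts in our proof, which has three steps.

\medskip
\noindent\textbf{The solvability condition and the edge mode.}
The airfoil is a closed streamline. The pressure is single-valued only if the
net flux of vorticity through a contour around it vanishes. This is the
Prandtl--Batchelor identity, and also the criterion of \cite{Howarth,Sears}. The
layers on the two sides of the airfoil violate it by an amount
$O(\sqrt\nu(1+\ell^{-1}))$.

At the corner, however, the vorticity equation has a positive singular solution
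$E$ with zero boundary values and finite enstrophy. A similar function is
familiar from hinged plates with concave corners \cite{NS}. We show that the flux
of $E$ is bounded below, so that a small multiple of $E$ restores the identity.
The circulation is then free to remove the singularity of the velocity.

\medskip
\noindent\textbf{Weighted estimates of the error equation.}
The vorticity equation is conformally invariant, as was observed for heat
transfer by Boussinesq \cite{Bouss}. In $D$ the Euler speed vanishes at two
stagnation points. Using von Mises variables and a multiplier which decreases
along the flow, we prove $L^1$ estimates for the vorticity weighted by the square
of this speed. In the far wake we use the equation for the total head, as in
\cite{GW,Amick}, together with Nash's inequality \cite{Nash}.

\medskip
\noindent\textbf{$L^\infty$ estimate and existence.}
The weighted estimates control the error in the velocity \emph{relative} to the
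Euler speed, even at the stagnation points. A Leray--Schauder argument then gives
the solution. Unlike \cite{FPZ}, we need no higher order expansion.

\medskip
Throughout we write
\[
\Lambda=\log\frac1\nu,\qquad \beta=1+\ell^{-1},\qquad \eta=\beta\sqrt\nu,
\qquad\text{so that}\qquad \delta=\eta\,\nu^{-\sigma}\Lambda^2 .
\]
Decreasing $\delta_0$ makes $\nu$ and $\eta$ as small as we wish. The constants
$c,C$, and those implied by $\ls$ and $\approx$, depend only on $\cB$. We write
$\zeta=x+iy$ and $\na^\perp=(\p_y,-\p_x)$. The radial derivative is $\p_r$, and
$B_R(\zeta)$ is a disc intersected with $D$. We fix an even cutoff
$0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

Section \ref{sec2} formulates the error equation and proves the weighted linear
estimates. Section \ref{sec3} estimates the velocity and proves Theorem
\ref{main}. The wall layer and the edge mode are constructed in Section
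\ref{sec4}. Two geometric lemmas are proved in the Appendix.

\section{Weighted linear estimates of the error equation}\label{sec2}

Write $u=\na_z^\perp\psi$ and $\om=\Delta_z\psi$, so that $\om$ is minus the
usual vorticity. In terms of the total head $H=p+\frac12|u|^2$, the momentum
equation reads
\begin{equation}\label{head}
\na H=\om\na\psi+\nu\na^\perp\om .
\end{equation}
This identity keeps its form under conformal maps. From now on we work in $D$,
and set
\[
v=\na^\perp\psi,\qquad J=|Z'|^2,\qquad
\cL=v\cdot\na-\nu\Delta,\qquad \cL^*=-v\cdot\na-\nu\Delta .
\]
Equation \eqref{head} says that $\na^\perp H=\om v-\nu\na\om$. A single-valued
$H$ therefore exists exactly when $\cL\om=0$ and the flux
\[
\cQ(\om):=\oint_{|\zeta|=2}(\om v-\nu\na\om)\cdot n\,dl
\]
vanishes. The Navier condition is $\om=(2\kappa+\ell^{-1})\p_n\psi$, where
$\kappa$ is the curvature of $\p\cB$, positive on convex parts. We shall thus
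solve
\begin{equation}\label{sys}
\left\{
\begin{aligned}
&\Delta\psi=J\om,\qquad \cL\om=0&&\text{in }D,\\
&\psi=0,\qquad \om=g[\psi]:=(2\kappa+\ell^{-1})|Z'|^{-1}\p_r\psi
 &&\text{on }\p D\setminus\{\zeta_T\},\\
&\cQ(\om)=0,\qquad v(\zeta_T)=0,\qquad v\to e_1\ \text{at infinity}.
\end{aligned}
\right.
\end{equation}
The stream function $\psi_*$ of $u_*$ is harmonic, so $\om$ is the vorticity of
the error $\psi-\psi_*$. The following lemma is proved in the Appendix.

\begin{lemma}\label{conf}
We have $Z'=(1-\zeta_T/\zeta)^{1-\sigma}G$ with $G\in C^1(\overline D)$ and
$|G|\approx1$. In particular, with $d_T=\min\{1,|\zeta-\zeta_T|\}$,
\[
J\approx d_T^{\,2-2\sigma},\qquad |\na J|\ls d_T^{\,1-2\sigma}.
\]
\end{lemma}

The front stagnation point of $u_*$ corresponds to $q_*=-e^{i\alpha}$. Viscosity
displaces it, so we use a family of reference flows. Put
$\ve_0=\frac1{100}\cos\alpha$. For $q\in\p D$ with $|q-q_*|\le3\ve_0$, define
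\[
W_q'(\zeta)=c_q\Big(1-\frac{\zeta_T}\zeta\Big)\Big(1-\frac q\zeta\Big),\qquad
c_q=(q_*/q)^{1/2},\qquad v_q=\overline{W_q'},
\]
with the root $c_q$ close to $1$. Since $\zeta W_q'$ is imaginary on $\p D$, the
field $v_q$ is a potential flow tangent to $\p D$. Moreover
$v_{q_*}=\na^\perp\psi_*$.

We call $\psi\in C^2(\overline D)$ \emph{attached} if $\psi=0$ on $\p D$,
$v\to e_1$ at infinity, and for some such $q$
\begin{equation}\label{att}
|v-v_q|\le\ve_0|v_q|\quad\text{in }\overline D .
\end{equation}
Then $q$ and $\zeta_T$ are the only zeros of $v$. Letting $\zeta\to\infty$ in
\eqref{att} gives $|q-q_*|\le2\ve_0$. Set
\[
\rho(\zeta)=\min\{|\zeta-\zeta_T|,|\zeta-q|\},\qquad d=\min\{1,\rho\}.
\]
We have $|v|\approx d$, and there is a constant $X_0\ge2$ such that
\begin{equation}\label{far}
|v-e_1|\le\tfrac1{10}\quad\text{for }|\zeta|\ge X_0 .
\end{equation}

In the rest of this section $\psi$ is a given attached function. The next lemma,
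also proved in the Appendix, supplies a streamwise coordinate $s$. The pair
$(s,\psi)$ plays the role of the von Mises variables.

\begin{lemma}\label{slem}
There are $s\in C^\infty(\overline D)$ and constants $c_0\approx1$, $S\approx1$
such that:
\begin{enumerate}
\item[(i)] $|\na s|\approx d$ and $v\cdot\na s-\nu|\Delta s|\ge c_0|\na s|^2$ in
$D$, and $\p_rs=0$ on $\p D$;
\item[(ii)] on $\p D$ we have $s\approx|\zeta-q|^2$ and $s\le S=s(\zeta_T)$;
moreover $s(\zeta_T(1+r))-S\approx r^2$ for small $r>0$, and
$s=\operatorname{Re}(c_q\zeta)+O(1)$;
\item[(iii)] for $h,t>0$ the set $\{|\psi|\le h,\ |s|\le t\}$ is compact, and the
integral of $d^2$ over it is at most $Cht$.
\end{enumerate}
\end{lemma}

By (i) and \eqref{far} we have the supersolutions
\begin{equation}\label{super}
\cL e^{c_0s/\nu}\ge0\ \text{ in }D,\qquad
\cL e^{x\pm2y}\ge0\ \text{ for }|\zeta|\ge X_0 .
\end{equation}

We often use the following standard fact. On a disc of radius $r$ on which
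$r|v|\ls\nu$, rescaling turns $\cL$ into the Laplacian with a bounded drift. The
interior and boundary sup, H\"older and gradient estimates and the Harnack
inequality then hold with uniform constants \cite[Chapters 8, 9]{GT}. We call
these the \emph{local estimates}. They apply with $r=\nu$ everywhere, and with
$r\approx\sqrt\nu$ where $d_T\ls\sqrt\nu$.

A function is called \emph{tame} if it is $O(\min\{1,e^{x-2|y|}\})$ as
$|\zeta|\to\infty$, where the constant may depend on $\nu$. A tame solution of
$\cL\om=0$ and its gradient are bounded at infinity in the sector
$\Sigma=\{|y|\le x\}$, and decay exponentially outside it. The two profiles from
which $\om$ is built are described next. They are constructed in Section
\ref{sec4}.

\begin{lemma}\label{profiles}
\begin{enumerate}
\item[(i)] Let $g$ be bounded and continuous on $\p D\setminus\{\zeta_T\}$. There
is a unique bounded tame solution $\om_g$ of $\cL\om_g=0$ with these boundary
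values. If $M\ge0$, $\cL M\ge0$ and $|g|\le M$ on $\p D$, then $|\om_g|\le M$.
\item[(ii)] The \emph{wall layer} $w:=\om_1$ satisfies $0\le w\le1$ and
$w\ls e^{x-2|y|}$. The measure $\mu=-\nu\,\p_rw\,dl$ on $\p D$ is nonnegative,
and
\begin{equation}\label{mu}
\mu(\{s\le t\})\ls\sqrt{\nu t}\quad(t\ge\nu),\qquad
\cQ(w)=\mu(\p D)\ls\sqrt\nu .
\end{equation}
\item[(iii)] There is a unique tame solution $E$ of $\cL E=0$, the \emph{edge
mode}, which vanishes on $\p D\setminus\{\zeta_T\}$ and is such that
$E-\sqrt\nu\,(|\zeta|^2-1)|\zeta-\zeta_T|^{-2}$ is bounded. That difference is
bounded by $C$, and
\begin{gather*}
0\le E\ls1+\sqrt\nu/d_T,\qquad \cQ(E)\gtrsim\nu,\\
E\ls\min\{e^{x-2|y|},\,e^{c_0(s-S)/\nu}\}\quad\text{where }d_T\ge\sqrt\nu .
\end{gather*}
\end{enumerate}
\end{lemma}

The solvability condition $\cQ(\om)=0$ now determines the strength of the edge
mode. With $g=g[\psi]$, we define
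\begin{equation}\label{omdef}
\om[\psi]:=\om_g+bE,\qquad b:=-\frac{\cQ(\om_g)}{\cQ(E)} .
\end{equation}
Note that $|g|\ls\beta$, because $|v|\ls d_T\ls|Z'|$. The main result of this
section is as follows.

\begin{proposition}\label{lin}
Let $\psi$ be attached and $\om=\om[\psi]$. Then
\begin{equation}\label{sup}
|\om|\ls\frac\eta\nu\Big(1+\frac{\sqrt\nu}{d_T}\Big)\ \text{ in }D,\qquad
|\om|\ls\nu^{-1}e^{x-2|y|}\ \text{ for }|\zeta|\ge2,
\end{equation}
and
\begin{equation}\label{morrey}
\int_{B_R(\zeta)}J|\om|\ls\eta\,\nu^{-\sigma}\Lambda\;R\,d(\zeta)
\qquad\text{for }\zeta\in\overline D,\ \ R\le\tfrac12\rho(\zeta).
\end{equation}
If in addition $f:=\Delta\psi$ satisfies $\|f\|_{L^2}\le\nu^{-2}$, then
$\|J\om\|_{L^2}\le\nu^{-2}$, and for $X\ge C$
\begin{equation}\label{tail}
\int_{|\zeta|>X}(J\om)^2\ls\nu^{-8}X^{-1/3}+\eta^2\int_{|\zeta|>X/3}f^2 .
\end{equation}
\end{proposition}

Estimates \eqref{sup} and \eqref{morrey} are proved in Subsection \ref{sub21},
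and the $L^2$ estimates in Subsection \ref{sub22}.

\subsection{The weighted positivity estimate}\label{sub21}

For $a\in\mathbb R$ and $h>0$ put $\Phi_{a,h}(t)=\min\{1,e^{-(t-a)/h}\}$. The kink
of this function is concave. Hence Lemma \ref{slem}(i) gives, as an inequality
between measures,
\begin{equation}\label{pos}
\cL^*\Phi_{a,h}(s)\ \ge\ \frac{c_0}{2h}\,|\na s|^2\,\Phi_{a,h}(s)\,
\mathbf 1_{\{s>a\}}\qquad\text{if }h\ge2\nu/c_0 .
\end{equation}
In the same way, \eqref{far} gives for $a\ge X_0$ and $h\ge2\nu$
\begin{equation}\label{posx}
\cL^*\Phi_{a,h}(x)\ \ge\ \frac1{3h}\,\Phi_{a,h}(x)\,\mathbf 1_{\{x>a\}}
+\frac\nu h\,\mathcal H^1|_{\{x=a\}} .
\end{equation}
Both multipliers decay exponentially in $\Sigma$. They may therefore be
integrated by parts against tame solutions, with no contribution from infinity.

Let $\Phi=\Phi_{a,h}(s)$ with $a>S$, or $\Phi=\Phi_{a,h}(x)$ with $a\ge X_0$. Then
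$\Phi=1$ near $\p D$. Integrating the divergence-free field $\om v-\nu\na\om$
against $\na\Phi$, we find for every tame solution $\om$
\begin{equation}\label{flux}
\cQ(\om)=\int_D\om\,\cL^*\Phi .
\end{equation}
In particular $\cQ$ is a positive functional. This fact does not depend on Lemma
\ref{profiles}.

\begin{lemma}\label{slab}
For $a\in\mathbb R$ and $h\ge2\nu/c_0$,
\[
\int_{\{a<s<a+h\}}w\,d^2\ls h\sqrt{\nu\min\{1,|a|+h\}},\qquad
\int_{\{a<s<a+h,\ d_T>2\sqrt\nu\}}E\,d^2\ls h\nu .
\]
\end{lemma}

\begin{proof}
Let $\Phi=\Phi_{a,h}(s)$. Since $\p_r\Phi=0$ and $v\cdot n=0$ on $\p D$, Green's
formula gives
\[
\int_Dw\,\cL^*\Phi=\int_{\p D}\Phi\,d\mu
\le\min\Big\{\mu(\p D),\ \sum_{k\ge0}e^{-k}\mu(\{s\le|a|+(k+1)h\})\Big\}.
\]
The first estimate follows from \eqref{mu} and \eqref{pos}.

Next let $E_1=(1-\chi(|\zeta-\zeta_T|/\sqrt\nu))E$. The function $\cL E_1$ is
supported where $\sqrt\nu\le d_T\le2\sqrt\nu$. There $|v|\ls\sqrt\nu$, $E\ls1$,
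and $|\na E|\ls\nu^{-1/2}$ by the local estimates. Hence $|\cL E_1|\ls1$. Since
$E_1\ge0$ vanishes on $\p D$, we have $\p_rE_1\ge0$ there, and so
\[
\int_DE_1\cL^*\Phi=\int_D\Phi\,\cL E_1-\nu\int_{\p D}\Phi\,\p_rE_1\le C\nu .
\]
Now use \eqref{pos} again.
\end{proof}

\begin{proof}[Proof of \eqref{sup}]
By Lemma \ref{profiles}(i), $|\om_g|\ls\beta w$. By \eqref{flux} and \eqref{mu},
$|\cQ(\om_g)|\ls\beta\sqrt\nu=\eta$. Thus $|b|\cQ(E)\ls\eta$ and
$|b|\ls\eta/\nu$. We record this as
\begin{equation}\label{major}
|\om|\le M:=C\beta w+|b|E,\qquad |b|\ls\eta/\nu,\qquad\cQ(M)\ls\eta .
\end{equation}
Since $\beta\le\eta/\nu$, Lemma \ref{profiles} gives \eqref{sup}.
\end{proof}

\begin{proof}[Proof of \eqref{morrey}]
Let $U=B_R(\zeta)$, and write $d$ for $d(\zeta)$. On $U$ the weights are
comparable to their values at $\zeta$, and $s$ varies by at most $CRd$. We first
claim that
\begin{equation}\label{m1}
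\int_U|\om|\ls\frac{\eta R}{\max\{d,\sqrt\nu\}} .
\end{equation}
Suppose that $Rd\ge\nu$ and that $U$ does not meet $B_{2\sqrt\nu}(\zeta_T)$. Then
$d\ge\sqrt\nu$, and \eqref{m1} follows from \eqref{major} and Lemma \ref{slab}
with $h\approx Rd$. In all other cases $R\ls\nu/\max\{d,\sqrt\nu\}$. Then
\eqref{m1} follows from \eqref{sup}, using $R\le d_T$ when $d_T\le\sqrt\nu$.

Fix a small constant $c_1$. If $|\zeta-q|\ge c_1$, then $J\approx d^{2-2\sigma}$
on $U$. As $\sigma<\frac12$, we have
$d^{1-2\sigma}\le\nu^{-\sigma}\max\{d,\sqrt\nu\}$, and \eqref{morrey} follows
from \eqref{m1}.

Suppose now that $|\zeta-q|<c_1$. We must use the vanishing of $g$ at $q$. Put
$X=C(d+\Lambda\sqrt\nu)$, with $C$ so large that $|s|\le X^2$ on $U$. If $c_1$ is
small, then $X^2\le S/2$. On $\p D$ we have
$|g|\ls\beta|\zeta-q|\ls\beta\sqrt s$. Lemma \ref{profiles}(i) and \eqref{super}
therefore give
\[
|\om_g|\ls\beta\big(Xw+e^{c_0(s-2X^2)/\nu}\big)\quad\text{in }D .
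\]
On $U$ the exponential is at most $e^{-c\Lambda^2}$, and $E\ls e^{-c/\nu}$. Hence
\[
|\om|\ls\beta(d+\Lambda\sqrt\nu)\,w+\nu^{10}\quad\text{on }U .
\]
If $Rd\ge\nu$, Lemma \ref{slab} with $h\approx Rd$ and $|a|+h\ls d^2$ gives
$\int_Uw\ls\sqrt\nu R$. If $Rd<\nu$, then $R\le\sqrt\nu$ and the same bound
follows from $w\le1$. Also $\int_Uw\ls R^2\le Rd$. Consequently
\[
\int_U|\om|\ls\beta(d+\Lambda\sqrt\nu)\,R\min\{\sqrt\nu,d\}+\nu^{10}R^2
\ls\eta\Lambda Rd .\qedhere
\]
\end{proof}

\subsection{Energy estimates in the far wake}\label{sub22}

Since $\cQ(\om)=0$, equation \eqref{head} defines a single-valued function $H$.
Direct computation gives
\begin{equation}\label{Heq}
\cL H=-\nu\om f,\qquad
|\na H|^2=\om^2|v|^2+\nu^2|\na\om|^2-\nu\,v\cdot\na(\om^2).
\end{equation}
The local estimates give
\begin{equation}\label{gradH}
|\na H(\zeta)|\ls\nu^{-2}\int_{B_\nu(\zeta)}|\om|\qquad\text{for }|\zeta|\ge2 .
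\end{equation}
By \eqref{sup}, $\na H$ decays exponentially outside $\Sigma$. We can thus
normalize $H$ so that $|H|\ls\nu^{-1}e^{-c|\zeta|}$ for $|\zeta|\ge2$ outside
$\Sigma$.

Let $X_1=X_0+1$. Apply \eqref{flux} and \eqref{posx} to the function $M$ in
\eqref{major}, with $h=2\nu$. For $x_0\ge X_1$ this gives
$\int_{|x-x_0|<\nu}|\om|\ls\eta\nu$. Integrating \eqref{gradH} along vertical
lines, we obtain
\begin{equation}\label{Hsup}
|H|\ls\eta\quad\text{for }x\ge X_1 .
\end{equation}

\smallskip
\noindent\emph{Step 1: the $L^2$ estimate.}
For $X\ge X_1$ let $m_X(x)$ increase from $0$ at $x=X$ to $1$ at $x=2X$, with
$|m_X'|+|m_X''|\ls1/X$. Put $m=m_Xe^{-x/Y}$ with $Y\ge1$. Testing the first
equation in \eqref{Heq} with $mH$ gives
\[
\nu\int m|\na H|^2=\frac12\int H^2(v_1m'+\nu m'')-\nu\int m\,\om fH .
\]
By \eqref{far}, $v_1m'+\nu m''\le CX^{-1}\mathbf 1_{\{X<x<2X\}}$. Since
$m'\ge-m$, the second identity in \eqref{Heq} gives
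\[
\int m|\na H|^2\ge\int m\,\om^2|v|^2+\nu\int\om^2v_1m'\ge\frac12\int m\,\om^2 .
\]
Use \eqref{Hsup} and Young's inequality, and let $Y\to\infty$. The result is
\begin{equation}\label{energy}
\int_{x>2X}\big(|\na H|^2+\om^2\big)
\ls\frac1{\nu X}\int_{X<x<2X}H^2+\eta^2\int_{x>X}f^2 .
\end{equation}
Take $X=X_1$. By \eqref{sup} and Lemma \ref{conf},
$\int_{x<2X_1}(J\om)^2\ls\nu^{-2}$. Therefore
\begin{equation}\label{L2}
\|J\om\|_{L^2}^2+\int_{x>2X_1}|\na H|^2\ls\nu^{-3}+\eta^2\nu^{-4}.
\end{equation}
As $\nu$ and $\eta$ are small, this gives $\|J\om\|_{L^2}\le\nu^{-2}$.

\smallskip
\noindent\emph{Step 2: decay.}
By Kato's inequality, $\cL|H|\le\nu|\om f|$. Test this with
$m_{X_1}(x)\Phi_{a,1}(x)$ for $a\ge2X_1$, and use the last term in \eqref{posx}:
\[
\nu\int_{\mathbb R}|H(a,y)|\,dy
\ls\int_{X_1<x<2X_1}|H|+\nu\int_{x>X_1}|\om f|\ls\nu^{-3}.
\]
On each vertical line we have Nash's inequality
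$\|H\|_{L^2}^2\ls\|H\|_{L^1}^{4/3}\|\p_yH\|_{L^2}^{2/3}$. Together with
H\"older's inequality and \eqref{L2}, it gives for $X\ge2X_1$
\[
\frac1X\int_{X<x<2X}H^2\ls\nu^{-16/3}\big(\nu^{-4}X^{-1}\big)^{1/3}
\le\nu^{-7}X^{-1/3}.
\]
Insert this in \eqref{energy}, with $X$ replaced by $X/3$. In $\Sigma$ the
inequality $|\zeta|>X$ implies $x>2X/3$. Outside $\Sigma$ we use \eqref{sup}.
This proves \eqref{tail} and completes the proof of Proposition \ref{lin}. \qed

\section{$L^\infty$ estimate and existence for the error equation}\label{sec3}

Put $\gamma=\frac12-\sigma$. Let $\cK$ be the set of $f\in C(\overline D)$ such
that
\begin{equation}\label{K}
\|f\|_{L^\infty}\le\nu^{-2},\quad [f]_{C^\gamma}\le\nu^{-4},\quad
\|f\|_{L^2}\le\nu^{-2},\quad
\int_{|\zeta|>X}f^2\le\nu^{-9}X^{-1/3}\ \ (X\ge1).
\end{equation}
These bounds force $f$ to tend to zero at infinity, uniformly on $\cK$. Hence
$\cK$ is convex and compact in the sup norm, and it contains $0$. For $f\in\cK$
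define
\begin{gather*}
\phi_f(\zeta)=\frac1{2\pi}\int_D
\log\frac{|\zeta||\zeta-\xi|}{|\zeta\bar\xi-1|}\,f(\xi)\,d\xi,\\
\psi[f]=\psi_*+\phi_f-\p_r\phi_f(\zeta_T)\log|\zeta| .
\end{gather*}
Then $\Delta\psi[f]=f$ in $D$, $\psi[f]=0$ on $\p D$, and
$\na\psi[f](\zeta_T)=0$. The last term in $\psi[f]$ adjusts the circulation.

\subsection{Estimates of the velocity}

\begin{lemma}\label{BS}
\begin{enumerate}
\item[(i)] For $f\in\cK$ we have $\phi_f\in C^{2,\gamma}_{\rm loc}(\overline D)$,
$\na^2\phi_f\in L^2(D)$, and $\na\phi_f\to0$ at infinity. The map
$f\mapsto\na\phi_f$ is continuous from $\cK$ to $C^1(\overline D)$ with the norm
of uniform convergence.
\item[(ii)] Let $f\in\cK$ vanish at $q$ and $\zeta_T$. Suppose that, for some
$\ve\ge\nu$,
\begin{equation}\label{mor}
\int_{B_R(\zeta)}|f|\le\ve R\,d(\zeta)\qquad\text{whenever }
R\le\tfrac12\rho(\zeta).
\end{equation}
Then, for $\zeta\in\overline D$ and $\zeta_0\in\{q,\zeta_T\}$,
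\[
|\na\phi_f(\zeta)|\ls\ve\Lambda,\qquad
|\na\phi_f(\zeta)-\na\phi_f(\zeta_0)|\ls\ve\Lambda\,|\zeta-\zeta_0| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\p_\zeta\phi_f=\frac1{4\pi}\int k(\zeta,\xi)f(\xi)\,d\xi$, where
\[
k(\zeta,\xi)=\frac1{\zeta-\xi}-\frac1{\zeta(\zeta\bar\xi-1)} .
\]
Since $|\zeta\bar\xi-1|\ge|\zeta-\xi|$ in $D\times D$,
\begin{equation}\label{kernel}
|k|\le\frac2{|\zeta-\xi|},\qquad
|\p_\zeta k|\ls\frac1{|\zeta-\xi|^2}+\frac1{|\zeta-\xi|}\quad\text{for }
|\zeta|\le2 .
\end{equation}

Let $X\ge1$. On a shell $Y<|\xi|<2Y$ with $Y\ge X$, from which $B_{1/X}(\zeta)$
is removed, the $L^2$ norm of $|\zeta-\xi|^{-1}$ is $O(\sqrt{\log(2Y)})$. Sum
over dyadic $Y$ using the last bound in \eqref{K}, and use the first bound on
$B_{1/X}(\zeta)$. This gives
\begin{equation}\label{fars}
\sup_\zeta\int_{|\xi|>X}\frac{|f(\xi)|}{|\zeta-\xi|}\,d\xi\ls\nu^{-5}X^{-1/8}.
\end{equation}
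It follows that $\na\phi_f$ tends to zero at infinity and depends continuously on
$f$ in the sup norm. Schauder estimates and interpolation give the same
continuity for $\na^2\phi_f$. The derivative of the first part of $k$ is a
Calder\'on--Zygmund kernel. The second part gives a holomorphic function
vanishing at infinity. Hence $\na^2\phi_f\in L^2$, and (i) is proved.

For (ii), note that each set $\{r\le\rho\le2r\}$ is covered by a bounded number
of discs admissible in \eqref{mor}. Therefore
\begin{equation}\label{mor2}
\int_{\{\rho\le R\}}|f|\ls\ve R\min\{1,R\},\qquad
\int_{B_R(\zeta)}|f|\ls\ve R\quad\text{for all }\zeta,\ R .
\end{equation}
In the integral $\int|f(\xi)||\zeta-\xi|^{-1}d\xi$, the regions
$|\xi|>\nu^{-50}$ and $|\xi-\zeta|<\nu^3$ contribute $O(\nu)$, by \eqref{fars}
and \eqref{K}. The rest meets $O(\Lambda)$ dyadic annuli centred at $\zeta$, and
each contributes $O(\ve)$. Thus
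\begin{equation}\label{pot}
\int_D\frac{|f(\xi)|}{|\zeta-\xi|}\,d\xi\ls\ve\Lambda,
\end{equation}
which proves the first estimate.

For the second we may assume that $r=|\zeta-\zeta_0|$ is small, so that
$\rho(\zeta)=r$. On $B_{4r}(\zeta_0)$ we estimate the two kernels separately. By
\eqref{mor2}, the kernel $k(\zeta_0,\cdot)$ contributes $O(\ve r)$, and so does
$k(\zeta,\cdot)$ outside $B_{r/2}(\zeta)$. Inside $B_{r/2}(\zeta)$, each dyadic
annulus about $\zeta$ contributes $O(\ve r)$ by \eqref{mor}, and the disc of
radius $\nu^3r$ contributes $O(\nu r)$. The total is $O(\ve\Lambda r)$.

By \eqref{kernel} and \eqref{pot}, the region outside $B_{4r}(\zeta_0)$
contributes at most
\[
Cr\Big(\ve\Lambda+\int_{B_1(\zeta_0)}
\frac{|f(\xi)|}{|\xi-\zeta_0|^2}\,d\xi\Big).
\]
In the last integral, the dyadic annulus of radius $r'$ contributes
$O(\min\{\ve,\nu^{-4}(r')^\gamma\})$. Here we use \eqref{mor2}, the H\"older
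bound in \eqref{K}, and $f(\zeta_0)=0$. The sum over $r'$ is $O(\ve\Lambda)$.
\end{proof}

\subsection{Existence for the error equation}

Let $\mathcal A$ be the set of $f\in\cK$ for which $\psi[f]$ is attached. Let
$\mathcal U\subset\mathcal A$ be the subset where \eqref{att} holds with some
constant smaller than $\ve_0$. Define
\[
T(f)=J\,\om[\psi[f]],\qquad f\in\mathcal A .
\]
A fixed point of $T$ gives a solution of \eqref{sys}.

\begin{lemma}\label{top}
The set $\mathcal A$ is closed, $\mathcal U$ is open in $\cK$, and
$0\in\mathcal U$. The map $T$ is continuous from $\mathcal A$ to $\cK$.
\end{lemma}

\begin{proof}
Closedness follows from Lemma \ref{BS}(i), since $q$ ranges over a compact set.
Clearly $0\in\mathcal U$.

Suppose that $|v-v_q|\le\ve|v_q|$ with $\ve<\ve_0$. Then
$\|\na(v-v_q)\|\le\ve|W_q''|$ at $q$ and at $\zeta_T$, in the operator norm. In
particular the tangential component of $v$ on $\p D$ has a simple zero at $q$.
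The field $\tilde v$ associated with a nearby $\tilde f\in\cK$ is close to $v$ in
$C^1$, so it vanishes at a nearby point $\tilde q\in\p D$. The difference
$\tilde v-v_{\tilde q}$ vanishes at $\tilde q$ and $\zeta_T$, and is close to
$v-v_q$ in $C^1$. Near these two points we integrate its gradient, and elsewhere
we use uniform closeness. This gives $|\tilde v-v_{\tilde q}|\le\ve'|v_{\tilde q}|$
with $\ve'<\ve_0$. Hence $\mathcal U$ is open.

We now check \eqref{K} for $T(f)=J\om$. By \eqref{sup},
\begin{equation}\label{Jom}
|J\om|\ls\nu^{-1}d_T^{\,1-2\sigma},
\end{equation}
which gives the first bound. The third is part of Proposition \ref{lin}. The
fourth follows from the third for bounded $X$. For larger $X$ it follows from
\eqref{tail}, because $\nu$ and $\eta$ are small.

For the H\"older bound, recall that $|\Delta\psi|\le\nu^{-2}$ and
$|\na\psi|\ls1$. The $W^{2,p}$ estimate gives $[\na\psi]_{C^\gamma}\ls\nu^{-2}$
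near $\p D$. On a disc $B_r(\zeta)$ with $r=\nu d_T(\zeta)$, Lemma \ref{conf}
then gives $[g]_{C^\gamma}\ls\nu^{-3}d_T^{-1-\gamma}$. The local estimates and
\eqref{sup} give the same bound for $[\om]_{C^\gamma}$ on $B_{r/2}(\zeta)$.
Therefore, on this disc,
\[
[J\om]_{C^\gamma}\ls\nu^{-3}d_T^{\,1-2\sigma-\gamma}\le\nu^{-3}.
\]
Pairs of points which do not lie in such a disc are handled by \eqref{Jom}. Hence
$[J\om]_{C^\gamma}\le\nu^{-4}$, and $T(f)\in\cK$.

Finally let $f_j\to f$ in $\mathcal A$. The bounds of Lemma \ref{profiles} are
uniform in $j$. Along a subsequence, the functions $\om_{g_j}$ and $E_j$ converge
locally uniformly in $\overline D\setminus\{\zeta_T\}$, and in $C^1$ in the
interior. The limits are tame solutions with the correct behaviour on $\p D$, so
by uniqueness they are $\om_g$ and $E$. The fluxes converge, and
$\cQ(E)\gtrsim\nu$. Hence $T(f_j)\to T(f)$ pointwise. Since $\cK$ is compact, the
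convergence is uniform.
\end{proof}

\begin{proposition}\label{exist}
If $\delta_0$ is small enough, then $T$ has a fixed point $f\in\mathcal U$, and
$\psi=\psi[f]$ satisfies
\begin{equation}\label{err}
|\na(\psi-\psi_*)|\ls\delta\,d_T\quad\text{in }\overline D .
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal S$ be the set of $f\in\mathcal A$ such that $f=tT(f)$ for some
$t\in[0,1]$. It is compact. We show first that $\mathcal S\subset\mathcal U$.

Let $f\in\mathcal S$, $\psi=\psi[f]$ and $\phi=\psi-\psi_*$. We have
$f(\zeta_T)=0$ by \eqref{Jom}, and $f(q)=tJ(q)g(q)=0$. By \eqref{morrey}, Lemma
\ref{BS}(ii) applies with $\ve=C\eta\nu^{-\sigma}\Lambda$, for which
$\ve\Lambda=C\delta$. Since $\na\phi(\zeta_T)=0$, we obtain \eqref{err}, and also
\[
|\na\phi(\zeta)-\na\phi(q)|\ls\delta|\zeta-q| .
\]
As $v(q)=0$, estimate \eqref{err} gives $|v_{q_*}(q)|\ls\delta$. Hence
$|q-q_*|\ls\delta$ and $\|v_{q_*}-v_q\|_{C^1}\ls\delta$. The field
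\[
v-v_q=\na^\perp\phi+(v_{q_*}-v_q)
\]
is thus $O(\delta)$. It vanishes at $q$ and $\zeta_T$, and its difference
quotients at these points are $O(\delta)$. Therefore
$|v-v_q|\ls\delta d\ls\delta|v_q|$, and $f\in\mathcal U$ if $\delta_0$ is small.

We conclude by the usual proof of the Leray--Schauder alternative. Choose a
continuous $\vartheta:\cK\to[0,1]$ which equals $1$ on $\mathcal S$ and $0$
outside $\mathcal U$. The map $f\mapsto\vartheta(f)T(f)$, extended by zero
outside $\mathcal A$, is a continuous self-map of the compact convex set $\cK$.
By Schauder's theorem it has a fixed point $f$. If $f\notin\mathcal A$, then
$f=0\in\mathcal U$, which is absurd. Hence $f\in\mathcal S$. Then
$\vartheta(f)=1$, and $f=T(f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\psi$ be given by Proposition \ref{exist}, and let $\om=\om[\psi]$. The pair
solves \eqref{sys}. Schauder estimates, applied alternately to $\psi$ and $\om$,
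show that both are smooth in $\overline D\setminus\{\zeta_T\}$. Define $H$ by
\eqref{head}, and put
\[
u=\na_z^\perp(\psi\circ Z^{-1}),\qquad p=H\circ Z^{-1}-\tfrac12|u|^2 .
\]
Then $(u,p)$ solves \eqref{ns}. By \eqref{err} and Lemma \ref{conf},
\[
|u-u_*|=\frac{|\na(\psi-\psi_*)|}{|Z'|}\ls\delta\,d_T^{\,\sigma}\le\delta .
\]

The Dirichlet integral is conformally invariant, and
$\bar u=2i\,\p_\zeta\psi/Z'$. Away from $\zeta_T$ the integral is finite by Lemma
\ref{BS}(i). Near $\zeta_T$ the function $\psi$ is $C^{2,\gamma}$, and both
$\na\psi$ and $\Delta\psi$ vanish at $\zeta_T$. Hence, for some constant $A$,
\[
\p_\zeta\psi=A(\zeta-\zeta_T)+\mathcal R,\qquad
\mathcal R=O(d_T^{1+\gamma}),\qquad \na\mathcal R=O(d_T^{\gamma}).
\]
By Lemma \ref{conf},
$|\na_\zeta u|=O(1+\sigma d_T^{\sigma-1}+d_T^{\sigma+\gamma-1})$. This is square
integrable, also when $\sigma=0$. Thus $\na u\in L^2(\Omega)$.

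Next, $\na p=\operatorname{div}(\nu\na u-u\otimes u)$, and the tensor is locally
in $L^2$. A neighbourhood of $z_T$ in $\Omega$ is a union of two Lipschitz
domains. On each of them a distribution with gradient in $H^{-1}$ belongs to
$L^2$. Hence $p\in L^2_{\rm loc}(\overline\Omega)$.

It remains to compute the force. By \eqref{gradH} and \eqref{morrey},
$\int_{2<|\zeta|<3}|\na H|\ls\delta$. So there is $r\in(2,3)$ such that $H$
oscillates by $O(\delta)$ on $\{|\zeta|=r\}$. Let $\mathcal C$ be the image of
this circle under $Z$.

Each field $\p_ju=\na^\perp\p_j\psi$ has zero flux through $\mathcal C$. The
viscous term in \eqref{force} therefore reduces to
$\pm\nu\oint_{\mathcal C}\om\,\tau\,dl$, which is $O(\eta)$ by \eqref{sup}.
Consequently
\[
\mathbf F=\oint_{\mathcal C}\Big(\tfrac12|u_*|^2n-(u_*\cdot n)u_*\Big)dl+O(\delta)
=(0,\Gamma_*)+O(\delta),
\]
where the last equality is the Kutta--Joukowski theorem for $u_*$.
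\end{proof}

\section{Construction of the wall layer and the edge mode}\label{sec4}

In this section we prove Lemma \ref{profiles}. The function $\psi$ is attached.
We solve each problem first in the annulus $D_L=\{1<|\zeta|<L\}$, with zero data
on the outer circle, and then let $L\to\infty$.

\subsection{Solvability and uniqueness}

Since $|v|\ls|\zeta-\zeta_T|$, the function $\cL\log|\zeta-\zeta_T|$ is bounded.
Add to $-\log|\zeta-\zeta_T|$ a large multiple of a positive solution of
$\cL h=1$ in $D_L$. This gives a nonnegative supersolution which blows up at
$\zeta_T$. The point $\zeta_T$ can therefore be ignored in the maximum principle
for bounded solutions.

Approximating $g$ by continuous functions, we obtain a bounded solution in $D_L$.
It is dominated by every $M$ as in part (i). By \eqref{super} it is also bounded
by $C\|g\|_{L^\infty}e^{x-2|y|}$, uniformly in $L$. A limit as $L\to\infty$ gives
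$\om_g$.

For uniqueness, let $\om$ be a bounded tame solution with zero boundary values,
and let $\ve>0$. In $\Sigma$ we have $s\to+\infty$, and outside $\Sigma$ we have
$\om\to0$. Hence
\[
|\om|\le\ve\big(1+e^{c_0s/\nu}\big)
\]
on all large circles. By \eqref{super} the same bound holds in $D$. Letting
$\ve\to0$ gives $\om=0$. This proves (i), and also the uniqueness in (iii).

\subsection{The wall layer}

The pointwise bounds on $w$ have just been proved, and $\mu\ge0$ because
$w\le1$. For $\nu\le t\le S$ we use a cutoff in the von Mises variables,
\[
\varphi=\chi\big(\psi/\sqrt{\nu t}\big)\,\chi(s/t).
\]
It has compact support, and equals $1$ on $\p D\cap\{s\le t\}$. Since
$v\cdot\na\psi=0$ and $|\na\psi|\approx|\na s|\approx d$, Lemma \ref{slem}(iii)
gives
\[
I:=\int_D\big(\nu|\na\varphi|^2+|v\cdot\na\varphi|\big)
\ls\Big(\frac1t+\frac\nu{t^2}\Big)\int_{\operatorname{supp}\varphi}d^2
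\ls\sqrt{\nu t}.
\]
Test $\cL w=0$ with $\varphi^2(1-w)$, which vanishes on $\p D$:
\[
\nu\int\varphi^2|\na w|^2
=2\nu\int\varphi(1-w)\na\varphi\cdot\na w
+\frac12\int(1-w)^2\,v\cdot\na\varphi^2 .
\]
Hence $\nu\int\varphi^2|\na w|^2\ls I$. Testing with $\varphi^2$ then gives
\[
\int_{\p D}\varphi^2\,d\mu
=\nu\int\na\varphi^2\cdot\na w-\int w\,v\cdot\na\varphi^2\ls I .
\]
This proves \eqref{mu} for $t\le S$, and the case $t=S$ covers all of $\p D$.
Finally, $\cQ(w)=\mu(\p D)$ by the divergence theorem.

\subsection{The edge mode}

We cut off the Poisson kernel at the scale $\sqrt\nu$:
\[
P=\sqrt\nu\,\frac{|\zeta|^2-1}{|\zeta-\zeta_T|^2}\,
\chi\Big(\frac{|\zeta-\zeta_T|}{\sqrt\nu}\Big).
\]
Then $0\le P\ls\sqrt\nu/d_T$, and $P=0$ on $\p D\setminus\{\zeta_T\}$. In $D$ we
have
\[
\cL P=\operatorname{div}(vP)-\nu\Delta P,\qquad
|vP|\ls\sqrt\nu,\qquad|\nu\Delta P|\ls1,
\]
and both terms are supported in $B_{2\sqrt\nu}(\zeta_T)$.

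Let $\tilde E\in H_0^1(D_L)$ solve $\cL\tilde E=-\cL P$. The drift term drops out
of the energy identity. Since $\tilde E$ vanishes on $\p D$, Poincar\'e's
inequality gives
$\|\tilde E\|_{L^2(B_{4\sqrt\nu}(\zeta_T))}\ls\sqrt\nu\|\na\tilde E\|_{L^2}$.
Therefore
\[
\nu\|\na\tilde E\|_{L^2}^2\ls\nu\|\na\tilde E\|_{L^2},
\qquad\text{that is,}\qquad \|\na\tilde E\|_{L^2}\ls1 .
\]
By the local estimates at the scale $\sqrt\nu$, the function $\tilde E$ is
continuous up to the boundary, and $|\tilde E|\ls1$ on
$B_{2\sqrt\nu}(\zeta_T)$. The maximum principle extends this bound to $D_L$.

The function $E=P+\tilde E$ solves $\cL E=0$. Its lower limit at every boundary
point is nonnegative, so $E\ge0$. Where $d_T=\sqrt\nu$ we have $E\ls1$ and
$|s-S|\ls\nu$. Comparison with the supersolutions \eqref{super} gives the
exponential bounds in (iii). All these estimates are uniform in $L$, and we let
$L\to\infty$.

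It remains to bound the flux from below. We have
$E(\zeta_T(1+r))\ge2\sqrt\nu/r-C$ for $r\le\sqrt\nu$, and this is at least $1$
when $r=c\sqrt\nu$. By Lemma \ref{slem}(ii) we can choose a constant $A$ so that
$2\nu\le s-S\ls\nu$ on the disc
\[
V=B_{c\sqrt\nu}\big(\zeta_T(1+A\sqrt\nu)\big).
\]
A Harnack chain of bounded length along the ray gives $E\gtrsim1$ on $V$. Apply
\eqref{flux} and \eqref{pos} with $a=S+\nu$ and $h=2\nu/c_0$. On $V$ we have
$|\na s|^2\approx\nu$ and $\Phi_{a,h}(s)\approx1$. Since $E\ge0$ everywhere,
\[
\cQ(E)\gtrsim\nu^{-1}\int_VE\,|\na s|^2\gtrsim\nu .
\]
This completes the proof of Lemma \ref{profiles}. \qed

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{conf}]
The domain $\Omega$ has a corner of opening $(2-\sigma)\pi$ with smooth sides. We
use the following result \cite[Theorem 3.9]{Pomm}: at a Dini-smooth corner of
opening $\theta\pi$, $0<\theta\le2$, the quotient
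$Z'(\zeta)/(\zeta-\zeta_T)^{\theta-1}$ extends continuously and without zeros to
a neighbourhood of $\zeta_T$ in $\overline D$. Away from $\zeta_T$, the map $Z$
is smooth up to the boundary and $Z'\ne0$, by the Kellogg--Warschawski theorem.
Thus $\log G$ is holomorphic in $D\cup\{\infty\}$ and continuous up to $\p D$.

Write $\zeta=\zeta_Te^{it}$ with $0<t<2\pi$. The tangent angle
$\arg(i\zeta Z')$ has derivative $\kappa|Z'|$, and
$\arg(1-e^{-it})=(\pi-t)/2$. Therefore
\[
\frac d{dt}\arg G=\kappa|Z'|-\frac{1+\sigma}2 .
\]
The right side is bounded, so $\arg G$ is Lipschitz on the circle. Conjugation
preserves $C^{k,1/2}$ by Privalov's theorem, and hence $\log G\in C^{1/2}$. The
factor $|Z'|$ vanishes at $\zeta_T$ to order $1-\sigma>\frac12$, and $\kappa$ is
Lipschitz on each side. It follows that $\kappa|Z'|\in C^{1/2}$ on the whole
circle. Privalov's theorem now gives $\log G\in C^{1,1/2}$ up to $\p D$.
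\end{proof}

\begin{proof}[Proof of Lemma \ref{slem}]
In polar coordinates the stream function of $v_q$ is
\[
\psi_q=(r-r^{-1})\sin(\theta+\arg c_q)+k\log r,\qquad |k|=|\zeta_T+q|<2 .
\]
Since $2\log r<r-r^{-1}$, it has exactly two zeros on each circle $r>1$. These
form two curves, running from $q$ and from $\zeta_T$ to infinity. They divide $D$
into the simply connected domains $D_\pm=\{\pm\psi_q>0\}$.

On each $D_\pm$ choose the primitive $W_q=\varphi_q+i\psi_q$ with $W_q(q)=0$. It
maps $D_\pm$ conformally onto a half-plane. The part of $\p D$ bounding $D_\pm$
is mapped onto an interval $[0,S_\pm]$, with $S_\pm\approx1$.

Put $S=\max S_\pm$. Choose smooth functions $\lambda_\pm$ with
$\lambda_\pm'\approx1$ and $|\lambda_\pm''|\ls1$, such that
\[
\lambda_\pm(t)=t\ \ \text{for }t\le S_\pm/3,\qquad
\lambda_\pm(t)=t-S_\pm+S\ \ \text{for }t\ge2S_\pm/3 .
\]
Define $s=\lambda_\pm(\varphi_q)$ on $D_\pm$. The two definitions match smoothly
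across both dividing curves. Moreover
\[
\na s=\lambda_\pm'\,v_q,\qquad \Delta s=\lambda_\pm''\,|v_q|^2,\qquad
v\cdot v_q\ge(1-\ve_0)|v_q|^2 .
\]
This gives (i) for small $\nu$.

The number $\zeta_T^2W_q''(\zeta_T)=-q^2W_q''(q)=c_q(\zeta_T-q)$ is real. It
equals $2\cos\alpha$ when $q=q_*$, so it is positive and bounded below for all
admissible $q$. Taylor expansion at $q$, at $\zeta_T$ and at infinity gives (ii).

For (iii), use $(\varphi_q,\psi_q)$ as coordinates on $D_\pm$. The area element
in these coordinates is $|v_q|^2\,dx\,dy$. By \eqref{att},
$\p\psi/\p\psi_q\ge1-\ve_0$. Hence the set in question is bounded, and for each
fixed $\varphi_q$ it is an interval of length $O(h)$ in $\psi_q$. Since
$|\varphi_q|\ls t$ on this set, its area is $O(ht)$.
\end{proof}

\end{document}
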